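\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\g}{\mathbf{g}}

\title[Soliton resolution for generic NLS]{Soliton Resolution for Generic Perturbations of the $L^2$-Supercritical Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study smooth Hamiltonian perturbations of
\[
i\partial_t u+\partial_x^2u+|u|^{2k}u=0,\qquad k>2,
\]
and of the three-dimensional cubic equation, which keep the phase, translation and Galilean symmetries. For a dense $G_\delta$ set of perturbations, we prove that every solution bounded in $H^1$ approaches a finite sum of solitary waves whose mutual distances diverge. The convergence holds as $t\to\infty$, with no exceptional times, in $L^\infty(\R)$ and in $L^q(\R^3)$, $2<q<6$, respectively. No smallness, decay, symmetry or spectral condition is imposed. For saturated nonlinearities on the line, the result applies to all $H^1$ data.

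The main step is a Liouville theorem: for a generic equation, every solution that does not radiate is a solitary wave. To reach such solutions in one dimension, we prove that a potential of the mass density is almost convex in space-time. The perturbations are nonlocal, and the unperturbed equations are not covered.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Our starting point is the focusing equation
\begin{equation}\label{pure}
i\partial_tu+\partial_x^2u+|u|^{2k}u=0,\qquad k>2 .
\end{equation}
Its solitary waves are unstable. Krieger and Schlag \cite{KS} proved that one soliton is asymptotically stable on a manifold of codimension one. For $k>\frac{11}{4}$, Chen and Moutinho \cite{CM} obtained the corresponding result, with codimension $m$, for $m$ well-separated solitons with distinct velocities. Earlier stability results for sums of solitons include \cite{MMT,Per}.

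These theorems describe solutions that start near a multi-soliton. The question behind them is the soliton resolution conjecture, which predicts that every bounded solution eventually consists of solitary waves and a dispersing remainder. Results of this kind are known for the integrable cubic equation \cite{BJM} and for the radial energy-critical wave equation \cite{DKM,JL}. For non-integrable Schr\"odinger equations, Tao \cite{Tao} showed that, in high dimensions, a bounded solution splits into a free wave and finitely many pieces which approach a compact set modulo translations. See \cite{HJW} for a recent discussion of this weak form of the conjecture.

The missing step is to identify those pieces as solitary waves. This cannot hold for every nonlinearity, since the cubic equation on the line has breathers. It is expected to hold for generic equations, as in Komech's conjecture on global attractors \cite{Kom}. The expected reason is that an oscillating structure loses energy to radiation. This mechanism has been justified near explicitly known solutions \cite{Sig,SW,Den}, and for large data when the nonlinearity acts at one point \cite{KK}.

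In this paper we carry out the missing step for large data and generic translation-invariant equations. Instead of linearizing around a hypothetical breather, we perturb the equation so that any change of shape emits a wave of very high frequency. At that frequency the rest of the dynamics is too smooth to cancel the wave.

\subsection{Main results}
\subsubsection{Some notations}
Let $d\in\{1,3\}$. We fix a reference nonlinearity $f_0$ under the following \emph{hypotheses}.
\begin{itemize}
\item[(H1)] $f_0\in C^\infty((0,\infty),\R)$, and $(s\partial_s)^jf_0(s)=o(s^{2/d})$ as $s\to0$ for every $j\geq0$.
\item[(H2)] If $d=3$, then $f_0(s)=s$.
\end{itemize}
For $d=1$, this includes $f_0(s)=s^k$ for all $k>2$.

A \emph{perturbation} is a pair $\g=(g,W)$ of real smooth functions. The function $g$ satisfies (H1). The function $W(X;S)$ depends on $X=(x_0,\dots,x_d)\in(\R^d)^{d+1}$ and $S=(s_0,\dots,s_d)\in(0,\infty)^{d+1}$. It is invariant under a common translation of the $x_i$, and under permutations of the pairs $(x_i,s_i)$. We require that, for every $j$, the seminorms
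\[
\sup_{s>0}\frac{|(s\partial_s)^jg(s)|}{\min(s,1)^{2/d}},\qquad
\max_{|\alpha|\leq j}\sup_{X,S}\Big(\sum_i\big(|x_i-x_0|+s_i+s_i^{-1}\big)\Big)^j|\partial^\alpha W(X;S)|
\]
be finite. They make the set $\X$ of perturbations a Fr\'echet space. All these functions are extended by zero to vanishing densities.

With $f=f_0+g$, we consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u+V[|u|^2]u=0,
\end{equation}
where
\[
V[\rho](x_0)=f(\rho(x_0))+\int\partial_{s_0}W\big(X;\rho(x_0),\dots,\rho(x_d)\big)\,dx_1\cdots dx_d .
\]
For $d=1$, we can write $W=U(x_1-x_0,s_0,s_1)$. The last term is then a two-body interaction of Hartree type, with a general dependence on the two densities.

Equation \eqref{nls} is invariant under phase rotations, translations and Galilean transformations. It conserves the mass, the momentum and the energy
\[
E(u)=\int|\nabla u|^2-\int G(|u|^2)-\frac1{d+1}\int W\big(X;|u(x_0)|^2,\dots,|u(x_d)|^2\big)\,dX,\qquad G(s)=\int_0^sf .
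\]
A \emph{profile} is a nonzero $\phi\in H^1(\R^d,\mathbb C)$ such that
\[
-\Delta\phi+\omega\phi=V[|\phi|^2]\phi\qquad\text{for some }\omega\in\R .
\]
It generates the solitary waves $e^{i(c\cdot x/2-|c|^2t/4+\omega t)}\phi(x-ct-y)$. By a \emph{bounded solution} we mean a solution $u\in C([0,\infty),H^1)$ of \eqref{nls} with $\sup_t\norm{u(t)}_{H^1}<\infty$.

\subsubsection{Soliton resolution}
\begin{theorem}\label{main}
Assume $\mathrm{(H1)}$ and $\mathrm{(H2)}$. There is a dense $G_\delta$ set $\mathcal R\subset\X$ with the following property. Let $\g\in\mathcal R$ and let $u$ be a bounded solution. Then there are a bounded integer-valued function $m(t)\geq0$ and, for $1\leq\ell\leq m(t)$, velocities $c_\ell(t)$, centers $y_\ell(t)$ and profiles $\phi_{\ell,t}$, with $|\phi_{\ell,t}|$ maximal at the origin, such that
\begin{equation}\label{res}
\lim_{t\to\infty}\Big\lVert u(t)-\sum_{\ell=1}^{m(t)}e^{ic_\ell(t)\cdot x/2}\phi_{\ell,t}\big(x-y_\ell(t)\big)\Big\rVert_{L^q}=0,
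\qquad
\lim_{t\to\infty}\min_{\ell\neq\ell'}|y_\ell(t)-y_{\ell'}(t)|=\infty .
\end{equation}
Here $2<q\leq\infty$ if $d=1$, and $2<q<6$ if $d=3$. If $d=1$, the velocities belong to a finite set depending only on $u$, and $\max_\ell|y_\ell(t)/t-c_\ell(t)|\to0$.
\end{theorem}

\begin{remark}
In contrast with \cite{KS,CM,Per}, the solution need not start near a multi-soliton, and it is only assumed to be in $H^1$. Collisions and equal velocities are allowed. Nothing is assumed about internal modes, resonances or the Fermi golden rule. Since $\mathcal R$ is dense, the theorem applies to equations arbitrarily close, in the topology of $\X$, to \eqref{pure} and to the cubic equation on $\R^3$. We know of no published large-data resolution into solitary waves for a non-integrable, translation-invariant, focusing Schr\"odinger equation.
\end{remark}

\begin{remark}
Theorem \ref{main} falls short of the conjecture for \eqref{pure} itself. We do not know whether $0\in\mathcal R$, and the proof needs the nonlocal term $W$. The remainder in \eqref{res} disperses in $L^q$, but we do not prove that it converges to a free wave in $H^1$. We also do not prove that $m(t)$ or the profiles converge. Finally, boundedness is a hypothesis, except in Corollary \ref{all} below.
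\end{remark}

We derive Theorem \ref{main} from a description of all limits of $u$.

\begin{theorem}\label{limits}
There is a dense $G_\delta$ set $\mathcal R\subset\X$ such that, for $\g\in\mathcal R$ and every bounded solution $u$, there are $\mu_0>0$ and, if $d=1$, a finite set $\mathcal V\subset\R$, with the following property. Suppose that $t_n\to\infty$ and
\[
u(t_n,\cdot+y_n)\rightharpoonup\psi\neq0\quad\text{weakly in }H^1 .
\]
Then $\psi=e^{ic\cdot x/2}\phi$ for a profile $\phi$, and $\norm{\psi}_{L^2}^2\geq\mu_0$. If $d=1$, then $c\in\mathcal V$ and $y_n/t_n\to c$.
\end{theorem}

\begin{corollary}\label{all}
Let $d=1$ and let $f_0$ be bounded from above, for instance $f_0(s)=s^k/(1+s^k)$ or $f_0(s)=s^k-s^{k'}$ with $2<k<k'$. For $\g\in\mathcal R$, the conclusion of Theorem \ref{main} holds for all initial data in $H^1(\R)$.
\end{corollary}
The corollary is proved in Appendix \ref{appB}.

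\begin{proof}[Proof of Theorem \ref{main} using Theorem \ref{limits}]
Let $A=\sup_t\norm{u(t)}_{H^1}$ and $t_n\to\infty$. We use the profile decomposition in $H^1$ \cite{HK}. Along a subsequence, there are translations $y_n^\ell$ with pairwise diverging distances, and weak limits $\psi^\ell$ of $u(t_n,\cdot+y_n^\ell)$, such that $\sum_\ell\norm{\psi^\ell}_{L^2}^2\leq A^2$ and
\[
\lim_{m\to\infty}\limsup_{n\to\infty}\Big\lVert u(t_n)-\sum_{\ell\leq m}\psi^\ell(\cdot-y_n^\ell)\Big\rVert_{L^4}=0 .
\]
By Theorem \ref{limits}, at most $A^2/\mu_0$ of the $\psi^\ell$ are nonzero, and each of those is a boosted profile. After a fixed translation, its modulus is maximal at the origin.

Consider now all sums as in \eqref{res} with at most $A^2/\mu_0$ terms, each of $H^1$ norm at most $A$, and with velocities in $\mathcal V$ if $d=1$. Let $e(t)$ be the infimum over these sums of
\[
\Big\lVert u(t)-\sum_\ell e^{ic_\ell\cdot x/2}\phi_\ell(x-y_\ell)\Big\rVert_{L^4}+\sum_{\ell\neq\ell'}\frac1{|y_\ell-y_{\ell'}|}+\mathbf 1_{\{d=1\}}\sum_\ell\Big|\frac{y_\ell}t-c_\ell\Big| .
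\]
We have shown that every sequence $t_n\to\infty$ has a subsequence along which $e(t_n)\to0$. Hence $e(t)\to0$, and we choose a near-minimizer at each time. The remainder is bounded in $H^1$, so the other values of $q$ follow by interpolation.
\end{proof}

\subsection{Organization and notations}
\subsubsection{Organization}
Section \ref{sec2} defines non-radiating solutions and reduces Theorem \ref{limits} to two propositions. Section \ref{sec3} proves that limits of bounded solutions do not radiate. Section \ref{sec4} proves the Liouville theorem, using a spectral lemma from Appendix \ref{appA}.

\subsubsection{Notations}
For the solution under discussion we write $\rho=|u|^2$ and $j=\operatorname{Im}(\bar u\nabla u)$, and we set $F(u)=V[|u|^2]u$. The norm of $C^{1/10}$ includes the supremum norm. Fix a radial $\zeta\in C_c^\infty$ with $\zeta=1$ on $\{|\xi|\leq1\}$ and $\zeta=0$ on $\{|\xi|\geq2\}$. We let $P_{\leq L}$ be the Fourier multiplier $\zeta(\xi/L)$, and $P_{>L}=1-P_{\leq L}$. The exponent $B$ is arbitrarily large, and implicit constants may depend on it.

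\section{Preliminaries and main ideas}\label{sec2}
\subsection{The nonlinearity}
Let $\gamma_0\in C_c^\infty((\R^d)^d)$ have integral one. For $h=(h_1,\dots,h_d)$ and $z\in\mathbb C^{d+1}$, set
\[
H(h,z)=\Big[f(|z_0|^2)\gamma_0(h)+\partial_{s_0}W\big(0,h_1,\dots,h_d;|z_0|^2,\dots,|z_d|^2\big)\Big]z_0 .
\]
Then
\begin{equation}\label{FH}
F(u)(x)=\int H\big(h,u(x),u(x+h_1),\dots,u(x+h_d)\big)\,dh .
\end{equation}
The function $H$ is $C^1$ in $z$ and decays rapidly in $h$. For bounded $\rho$, we have
\begin{equation}\label{Vbound}
|V[\rho]|\lesssim\rho^{2/d}.
\end{equation}
The part of $F$ coming from $(g,W)$ is globally Lipschitz on $L^2$ and grows at most linearly on $H^1$. Thus the usual local theory in $H^1$ and the conservation laws apply \cite{Caz}. If $d=3$, this theory also bounds a bounded solution in $L^{10}([t,t+1]\times\R^3)$, uniformly in $t$.

Since $\partial_t\rho=-2\operatorname{div}j$, a solution with $\norm{u(t)}_{H^1}\leq A$ satisfies
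\begin{equation}\label{flux}
\int_{|x|\geq2L}\rho(t)\leq\int_{|x|\geq L}\rho(0)+\frac{CA^2|t|}{L},\qquad L>0 .
\end{equation}

\subsection{Non-radiating solutions}
The category argument needs a notion of non-radiation that survives passage to the limit. We therefore use a quantitative one.

\begin{definition}
For $n\in\mathbb N$, let $\K_n(\g)$ be the set of solutions $v\in C(\R,H^1)$ of \eqref{nls} such that
\[
\sup_t\big(\norm{v(t)}_{H^1}+\norm{v(t)}_{C^{1/10}}\big)\leq n
\]
and, for all $t\in\R$ and $|T|\geq1$,
\begin{align}
\Big|\int b\,\big(|v(t+T)|^2-|v(t)|^2\big)\Big|&\leq n|T|^{3/4}\norm{b''}_{L^1}&&\text{for all }b\in C_c^\infty(\R),\text{ if }d=1,\label{nr1}\\
|\langle v(t+T),e^{iT\Delta}\varphi\rangle|&\leq n|T|^{-1/2}\norm{\varphi}_{L^1}&&\text{for all }\varphi\in\mathcal S(\R^3),\text{ if }d=3.\label{nr3}
\end{align}
We set $\K(\g)=\bigcup_n\K_n(\g)$.
\end{definition}
These sets are invariant under space-time translations.

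\begin{lemma}\label{compact}
\begin{itemize}
\item[(a)] If $\g_k\to\g$ in $\X$ and $v_k\in\K_n(\g_k)$, then a subsequence converges to some $v\in\K_n(\g)$, locally uniformly on $\R^{1+d}$ and weakly in $H^1$ at each time.
\item[(b)] If $v\in\K(\g)$, then $e^{-it\Delta}v(t)\rightharpoonup0$ in $L^2$ as $t\to\pm\infty$. Consequently, with integrals understood as weak limits,
\begin{equation}\label{duh}
v(t)=-i\int_t^\infty e^{i(t-s)\Delta}F(v(s))\,ds,\qquad\int_\R e^{-is\Delta}F(v(s))\,ds=0 .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
(a) The derivatives $\partial_tv_k$ are bounded in $H^{-1}$, so the Arzel\`a--Ascoli theorem gives the convergence. The equation passes to the limit by \eqref{FH}, and so do all the inequalities. Since $F(v)\in L^\infty_tH^1$, Duhamel's formula gives $v\in C(\R,H^1)$.

(b) For $d=3$ this is immediate from \eqref{nr3}. For $d=1$, apply \eqref{nr1} with $t=0$ and $b=b_0(x/T)$, where $b_0\in C_c^\infty(\R\setminus\{0\})$. This gives
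\begin{equation}\label{cone}
\int b_0(x/T)|v(T,x)|^2\,dx\to0\qquad\text{as }|T|\to\infty .
\end{equation}
If $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$, then $e^{iT\Delta}\varphi$ is concentrated, up to $o(1)$ in $L^2$, where $x/T$ lies in a compact subset of $\R\setminus\{0\}$. Hence $\langle v(T),e^{iT\Delta}\varphi\rangle\to0$, and such $\varphi$ are dense.
\end{proof}

\subsection{Main ideas for the proof of Theorem \ref{limits}}
We follow the scheme of compactness and rigidity introduced by Martel and Merle \cite{MM}. The role of non-radiating solutions is as in \cite{DKM}.

\begin{proposition}\label{propA}
Let $\g\in\X$ be arbitrary and let $u$ be a bounded solution. Suppose that $t_n\to\infty$ and $u(t_n,\cdot+y_n)\rightharpoonup\psi\neq0$ in $H^1$. Then $\norm{\psi}_{L^\infty}\leq C(u)$, and
\[
\psi=e^{ic\cdot x/2}v(0)\qquad\text{for some }v\in\K(\g).
\]
If $d=3$, we can take $c=0$. If $d=1$, the sequence $y_n/t_n$ is bounded and $c$ can be any of its limit points. In that case, for each $\mu_0>0$, only finitely many values of $c$ arise from limits with $\norm\psi_{L^2}^2\geq\mu_0$.
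\end{proposition}

\begin{proposition}[Liouville theorem]\label{propB}
There is a dense $G_\delta$ set $\mathcal R\subset\X$ such that, for $\g\in\mathcal R$, every nonzero $v\in\K(\g)$ is a solitary wave with $\omega\geq0$. If $d=1$, its velocity is zero.
\end{proposition}

For $d=3$, Proposition \ref{propA} follows from dispersive decay, as in \cite{Tao}. On the line, waves can travel between distant solitons without decaying, and we need a monotonicity argument.

For Proposition \ref{propB}, consider the map
\[
(t,x)\longmapsto\big(\rho(t,x),\rho(t,x+h_1),\dots,\rho(t,x+h_d)\big)\in\R^{d+1}.
\]
For a traveling wave its rank is at most $d$. If the rank is $d+1$ somewhere, a narrow bump added to $W$ is switched on only near isolated points of space-time. It then acts as a point source, which violates \eqref{duh}. A function of $\rho(t,x)$ alone cannot isolate such points, and this is why we need $W$.

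\subsubsection{Proof of Theorem \ref{limits} using Propositions \ref{propA} and \ref{propB}}
The two propositions show that $\psi=e^{ic\cdot x/2}\phi$ for a profile $\phi$ with $\omega\geq0$. By \eqref{Vbound} and the Gagliardo--Nirenberg inequality,
\[
\norm{\nabla\phi}_{L^2}^2\leq\int V[|\phi|^2]|\phi|^2\lesssim\norm\phi_{L^2}^{4/d}\norm{\nabla\phi}_{L^2}^2,
\]
with a constant depending only on $u$ and $\g$. This gives $\mu_0$, and then Proposition \ref{propA} gives $\mathcal V$.

If $d=1$, then $\operatorname{Im}(\bar\phi\phi')$ is constant and integrable, hence zero. Thus $c$ equals twice the ratio of the momentum of $\psi$ to its mass. All limit points of $y_n/t_n$ therefore coincide. \qed

\section{Proof of Proposition \ref{propA}}\label{sec3}
Throughout this section, constants depend on $f_0$, $\g$ and $A=\sup_t\norm{u(t)}_{H^1}$. Passing to a subsequence, we may assume that $u(t_n+t,y_n+x)$ converges to a solution $\tilde v\in L^\infty(\R,H^1)$ with $\tilde v(0)=\psi$. The convergence holds weakly in $H^1$ at each time, and locally uniformly in time in $L^4_{\rm loc}$.

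\subsection{An almost convex potential on the line}
Let $d=1$. Since $\partial_t\rho=-2\partial_xj$, there is a Lipschitz function $\Phi$ on $[0,\infty)\times\R$ with
\[
\Phi(0,0)=0,\qquad\partial_y\Phi=\int_{-\infty}^y\rho\,dx,\qquad\partial_t\Phi=-2\int_{-\infty}^yj\,dx .
\]

\begin{lemma}\label{convex}
Let $y_0,c\in\R$ and $\Phi_0(t)=\Phi(t,y_0+ct)$. If $T\geq1$, $0\leq t_1<t_2<t_3$ and $t_3-t_1\leq2T$, then
\[
\Phi_0(t_2)\leq\frac{(t_3-t_2)\Phi_0(t_1)+(t_2-t_1)\Phi_0(t_3)}{t_3-t_1}+CT^{3/4},
\]
where $C$ does not depend on $y_0$ or $c$.
\end{lemma}

The idea is to move the line to a place where the density is low, by a maximization which preserves convexity. This is in the spirit of Graf's construction \cite{Graf} and of the monotonicity formulas of \cite{MMT}. A related projection with a slope constraint is used in \cite{Yang,Blow} to prove finite-time blow-up.

\begin{proof}
\emph{Step 1. The second derivative.}
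Let $\kappa\in C_c^\infty(-1,1)$ be even and nonnegative, with integral one. Set
\[
R=T^{1/4},\qquad\lambda=T^{-3/4},\qquad\kappa_R=R^{-1}\kappa(\cdot/R),\qquad\Phi_R=\kappa_R*_y\Phi .
\]
We use the momentum identity $\partial_tj=-\partial_x(2|u_x|^2-\frac12\rho_{xx})+\rho V_x$. At a point $(t,z)$, with $b(x)=\int_x^\infty\kappa_R(y-z)\,dy$, it gives
\begin{equation}\label{second}
(\partial_t+c\partial_z)^2\Phi_R=\int\kappa_R(x-z)|2u_x-icu|^2-\int\kappa_R''(x-z)\rho-2\int b\rho V_x .
\end{equation}
Write $W=U(x_1-x_0,s_0,s_1)$, so that $U(h,s,\sigma)=U(-h,\sigma,s)$. Integrating by parts and using this symmetry, we find
\[
\int b\rho V_x=-\int b'\Big(\rho V-G(\rho)-\int U\,dy\Big)dx-\frac12\iint\big(b(x)-b(y)\big)\partial_hU\,dx\,dy,
\]
where $U$ and $\partial_hU$ are evaluated at $(y-x,\rho(x),\rho(y))$.

We have $|\rho V|+|G(\rho)|\lesssim\rho^3$ and $|U|+|\partial_hU|\lesssim\langle x-y\rangle^{-20}\rho(x)^3$. Moreover $|b'|\lesssim R^{-1}$, and $b'$ is supported in $[z-R,z+R]$. If $|x-z|>2R$ and $b(x)\neq b(y)$, then $|x-y|\geq R$. Hence, with $I=[z-3R,z+3R]$,
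\begin{equation}\label{lower}
(\partial_t+c\partial_z)^2\Phi_R(t,z)\geq-C\Big(R^{-3}\int_I\rho+R^{-1}\int_I\rho^3+R^{-10}\Big).
\end{equation}

\emph{Step 2. Choice of the line.}
Define
\[
\Psi(t)=\max_{y\in\R}\Big[\Phi_R(t,y+ct)-\frac\lambda2(y-y_0)^2\Big].
\]
Since $\Phi$ is Lipschitz, $|\Psi-\Phi_0|\lesssim R+\lambda^{-1}\lesssim T^{3/4}$.

Let $y$ be a maximizer at time $t$, and let $z=y+ct$. Comparing $y$ with $y\pm5R$, we obtain
\[
R\int_I\rho\leq\int(5R-|x-z|)_+(\kappa_R*\rho)\,dx=\Phi_R(t,z+5R)+\Phi_R(t,z-5R)-2\Phi_R(t,z)\leq25\lambda R^2 .
\]
Thus $\int_I\rho\lesssim T^{-1/2}$. The $H^1$ bound gives $\sup_I\rho\lesssim T^{-1/4}$, so $\int_I\rho^3\lesssim T^{-1}$. The right side of \eqref{lower} is therefore at least $-CT^{-5/4}$.

At each time, then, the continuous function $\Psi$ is touched from below by a $C^2$ function whose second derivative there is at least $-CT^{-5/4}$. It follows that $\Psi(t)+CT^{-5/4}t^2$ is convex. Since $T^{-5/4}T^2=T^{3/4}$, the lemma follows.
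\end{proof}

\subsection{The case $d=1$}
By \eqref{flux} with $L=|y_n|/4$, the limit $\psi$ would vanish if $y_n/t_n$ were unbounded. So we may assume that $y_n/t_n\to c$. Consider the chord slopes
\[
D^\pm(t,y;T)=\pm\frac{\Phi(t\pm T,y\pm cT)-\Phi(t,y)}{T}.
\]
Apply Lemma \ref{convex} on successive dyadic scales and sum the errors. For $1\leq T\leq T'$, we get
\begin{equation}\label{slopes}
D^+(t,y;T)\leq D^+(t,y;T')+CT^{-1/4},\qquad D^-(t,y;T)\geq D^-(t,y;T')-CT^{-1/4},
\end{equation}
where $T'\leq t$ in the second inequality.

The first inequality shows that $D^+(t,y;T')$ has a limit $\mathfrak h(c)$ as $T'\to\infty$. Since $\Phi$ is Lipschitz, this limit does not depend on $(t,y)$, and $\mathfrak h(c)=\lim_{t\to\infty}\Phi(t,ct)/t$. For the same reason,
\[
D^-(t,y;t)\to\mathfrak h(c)\qquad\text{if }t\to\infty\text{ and }y/t\to c .
\]
Now $D^+(t,y;T)=D^-(t+T,y+cT;T)$, so \eqref{slopes} bounds this slope from both sides. For fixed $t$ and $T\geq1$, and uniform in $y$ on bounded sets, we obtain
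\[
\big|\Phi(t_n+t+T,y_n+y+cT)-\Phi(t_n+t,y_n+y)-T\mathfrak h(c)\big|\leq CT^{3/4}+o(1).
\]
Multiply the expression inside the absolute value by $b''(y-ct)$, where $b\in C_c^\infty$, and integrate in $y$. The constant $T\mathfrak h(c)$ drops out, and $\partial_y^2\Phi=\rho$. In the limit $n\to\infty$ we get \eqref{nr1} for the boosted solution
\[
v(t,x)=e^{-i(cx/2+c^2t/4)}\tilde v(t,x+ct).
\]
The H\"older bound and the bound on $\psi$ follow from Sobolev's embedding. Hence $v\in\K(\g)$.

The function $\mathfrak h$ is convex and Lipschitz, because $\Phi(t,\cdot)$ is. For $\tau>0$,
\[
\mathfrak h(c+\tau)+\mathfrak h(c-\tau)-2\mathfrak h(c)=\lim_{n\to\infty}\int\Big(\tau-\Big|\frac x{t_n}-c\Big|\Big)_+\rho(t_n,x)\,dx\geq\tau\norm\psi_{L^2}^2 .
\]
So $\mathfrak h'$ jumps at $c$ by at least $\norm\psi_{L^2}^2$. It has only finitely many jumps of size at least $\mu_0$.

\subsection{The case $d=3$}
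Put $v=\tilde v$. Since $|F(u)|\lesssim|u|^{7/3}+|u|^3$, the norm $\norm{F(u(t))}_{L^1}$ is bounded. For $\varphi\in\mathcal S$, the dispersive estimate gives
\begin{equation}\label{disp}
\Big|\frac d{ds}\langle u(s),e^{i(s-s_0)\Delta}\varphi\rangle\Big|\lesssim|s-s_0|^{-3/2}\norm\varphi_{L^1}.
\end{equation}
In particular, $e^{-is\Delta}u(s)$ has a weak limit $u_+$ as $s\to\infty$.

Take $s_0=t_n+t$ and replace $\varphi$ by $\varphi_n=\varphi(\cdot-y_n)$. Integrate \eqref{disp} over $[s_0+T,\infty)$ if $T\geq1$, and over $[0,s_0+T]$ if $T\leq-1$. The boundary terms at $\infty$ and at $0$ are $\langle u_+,e^{-is_0\Delta}\varphi_n\rangle$ and $\langle u(0),e^{-is_0\Delta}\varphi_n\rangle$. Both tend to zero as $n\to\infty$, by dispersion and density. This proves \eqref{nr3}, and hence \eqref{duh}.

It remains to prove the H\"older bound. By \eqref{FH} and H\"older's inequality,
\[
\norm{F(v)}_{W^{1,1}}\lesssim1,\qquad\norm{F(v)}_{W^{1,10/7}}\lesssim1+\norm{v}_{L^{10}}^2 .
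\]
In the first formula of \eqref{duh}, the integral over $s\geq t+1$ is therefore bounded in $W^{1,\infty}$. The rest is bounded in $W^{1,10/3}\subset C^{1/10}$ by
\[
C\int_0^1\tau^{-3/5}\big(1+\norm{v(t+\tau)}_{L^{10}}^2\big)\,d\tau\lesssim1,
\]
because $v$ inherits the space-time $L^{10}$ bound of $u$. Thus $F(v)\in L^\infty_tH^1$, so $v\in C(\R,H^1)$ and $v\in\K(\g)$. This completes the proof of Proposition \ref{propA}. \qed

\section{Proof of Proposition \ref{propB}}\label{sec4}
We first work with nonlinearities which vanish at small amplitude. We return to the whole space $\X$ in \S\ref{final}.

\subsection{Flat nonlinearities}
For $a>0$, let $\X_a$ be the set of $\g\in\X$ such that $f_0+g=0$ on $(0,a]$, and $W=0$ whenever some $s_i\leq a$. It is a closed affine subspace of $\X$. Cutting off $f_0+g$ and $W$ at small densities, and using (H1), we see that $\bigcup_{a>0}\X_a$ is dense in $\X$.

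Let $\g\in\X_a$ and fix $n$. Then $H$ is smooth in $z$, and we set
\[
|H|_r=\int\norm{H(h,\cdot)}_{C^r(|z|\leq Cn)}\,dh
\]
for a large absolute constant $C$. Moser's inequality \cite[Chapter 13]{Tay}, applied in \eqref{FH}, gives
\begin{equation}\label{moser}
\norm{F(w)}_{H^r}\lesssim|H|_{\lceil r\rceil+1}\norm w_{H^r}\qquad\text{for }r\geq0,\ \norm w_{L^\infty}\lesssim n .
\end{equation}

Choose $\eta=\eta(a,n)>0$ with the following property. If $\norm{w}_{C^{1/10}}\leq n$ and $|w(x_0)|^2\geq a$, then $w$ has mass greater than $2\eta$ in the unit ball around $x_0$. For $R\in\mathbb N$, let
\[
\K_{n,R}(\g)=\Big\{v\in\K_n(\g):\int_{|x|\geq R}|v(0)|^2\leq\eta\Big\}.
\]
Each $v\in\K_n(\g)$ belongs to this set for all large $R$. By \eqref{flux}, there is $R_1=R_1(a,n,R)\geq R$ such that every $v\in\K_{n,R}(\g)$ satisfies
\begin{equation}\label{support}
\operatorname{supp}F(v(t))\subset\{\rho(t)\geq a\}\subset\{|x|\leq R_1(1+|t|)\}.
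\end{equation}
Fix a smooth cutoff $0\leq\chi\leq1$, equal to one for $|x|\leq4R_1+2$ and supported in $|x|\leq4R_1+3$. Put $w=\chi v$. Flatness gives $F(v(t))=F(w(t))$ for $|t|\leq3$.

For a parameter $\Lambda\geq1$, we also use the norm
\[
\norm z_*=\norm{(1-\Lambda^{-2}\Delta)^{-d/2}z}_{L^2}.
\]
It is invariant under translations and under $e^{it\Delta}$. By Plancherel's theorem and duality,
\begin{equation}\label{star}
\norm z_*\leq\norm z_{L^2},\qquad\norm z_*\lesssim\Lambda^{d/2}\norm z_{L^1},\qquad\norm{bz}_*\lesssim\max_{|\alpha|\leq d}\Lambda^{-|\alpha|}\norm{\partial^\alpha b}_{L^\infty}\norm z_* .
\end{equation}

The next lemma expresses that a wave of frequency $L$ leaves the support of the nonlinearity in time $O(1/L)$.

\begin{lemma}\label{exit}
There is $C_1=C_1(R_1)$ such that, for $v\in\K_{n,R}(\g)$, $L\geq C_1$ and $|t|\leq3-C_1/L$,
\[
\norm{P_{>4L}w(t)}\lesssim\int_t^{t+C_1/L}\norm{P_{>L}F(w(s))}\,ds+L^{-B}.
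\]
Here $\norm\cdot$ is either $\norm\cdot_{L^2}$ or $\norm\cdot_*$. The constant depends only on $a,n,R,B$ and $|H|_1$.
\end{lemma}
\begin{proof}
Since $\chi$ is smooth, $\norm{P_{>4L}(\chi P_{\leq L}v)}_{L^2}\lesssim L^{-B}$. It remains to estimate $\chi P_{>L}v(t)$, for which we use \eqref{duh}. The part $t\leq s\leq t+C_1/L$ gives the integral in the statement.

Let $\tau=s-t\geq C_1/L$, $x\in\operatorname{supp}\chi$ and $y\in\operatorname{supp}F(v(s))$. By \eqref{support},
\[
|x-y|\leq8R_1+3+R_1\tau\leq L\tau
\]
if $C_1$ is large. For $|\xi|\geq L$, the phase $(x-y)\cdot\xi+\tau|\xi|^2$ then has gradient of size at least $\tau|\xi|$. Repeated integration by parts bounds the kernel of $e^{-i\tau\Delta}P_{>L}$ at $x-y$ by $C_BL^d(\tau L^2)^{-B}$. Since $F(v(s))$ is bounded in $L^1$, these times contribute $O(L^{d-1-B})$.
\end{proof}

\begin{lemma}\label{smooth}
Every $v\in\K_{n,R}(\g)$ is of class $C^2$. Its $C^2$ norm on $[-2,2]\times\{|x|\leq4R_1+1\}$ is bounded in terms of $a,n,R$ and $|H|_8$.
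\end{lemma}
\begin{proof}
Suppose that $w$ is bounded in $H^r$ on an interval contained in $[-3,3]$. By Lemma \ref{exit} and \eqref{moser}, we have $\norm{P_{>4L}w}_{L^2}\lesssim L^{-r-1}$ for large $L$ on a slightly smaller interval. So $w$ is bounded in $H^{r+1/2}$ there. Starting from $r=1$, we reach a bound in $H^7$ on $[-2,2]$.

Hence $w\in C([-2,2],H^6)$, and $H^6\subset C^4$. The equation now gives two time derivatives where $\chi=1$, since $F(v)$ only involves the values of $v$ on $\{\rho\geq a\}$. Translating and increasing $R$, we get $v\in C^2(\R^{1+d})$.
\end{proof}

\subsection{A change of shape produces radiation}
For $h=(h_1,\dots,h_d)$ and $h_0=0$, define
\[
\Theta_h(t,x)=\big(\rho(t,x+h_i)\big)_{0\leq i\leq d},\qquad J_h=\det D_{t,x}\Theta_h,\qquad M_h=\det\big(\nabla_x\rho(t,x+h_i)\big)_{1\leq i\leq d}.
\]
Let $p=(p_0,\dots,p_d)$ have distinct entries, all larger than $a+1/R$. Denote by $Z(\g)=Z_{n,R,h,p}(\g)$ the set of $v\in\K_{n,R}(\g)$ such that
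\begin{itemize}
\item[(Z1)] $\Theta_h(0,0)=p$ and $|M_h(0,0)|\geq1/R$;
\item[(Z2)] $|J_h(t,x)|\geq1/R$ whenever $|t|\leq1$ and $|\Theta_h(t,x)-p|<1/R$.
\end{itemize}

\begin{proposition}\label{key}
The set $\{\g\in\X_a:Z(\g)\neq\emptyset\}$ is closed and has empty interior in $\X_a$.
\end{proposition}
\begin{proof}
Conditions (Z1) and (Z2) only involve points where $\rho>a$. By \eqref{support} and Lemmas \ref{compact} and \ref{smooth}, they pass to the limit along a convergent sequence in $\X_a$. So does the condition defining $\K_{n,R}$. This proves that the set is closed.

\emph{Step 1. The perturbation.}
Fix $\g\in\X_a$ and an integer $\nu\geq20$. Let $\gamma\geq0$ be a smooth bump of integral one on $\R^{d^2}\times\R^{d+1}$. For large $K$, set
\[
\Gamma(X;S)=K^{d^2-1}\gamma\Big(K(x_i-x_0-h_i)_{1\leq i\leq d},\,K(S-p)\Big),\qquad\varepsilon=K^{-\nu}.
\]
Let $\Gamma^{\rm s}$ be $1/d!$ times the sum of $\Gamma$ over all permutations of the pairs $(x_i,s_i)$. Put $\g_K=\g+(0,\varepsilon\Gamma^{\rm s})$, which lies in $\X_a$.

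Derivatives of order $r$ of $\varepsilon\Gamma^{\rm s}$ are $O(K^{r+d^2-1-\nu})$. So, given a neighborhood of $\g$, we can choose $\nu$ such that $\g_K$ lies in it for all large $K$. Also, the norms $|H|_8$ associated with $\g_K$ are bounded. It suffices to prove that $Z(\g_K)=\emptyset$ for large $K$.

Suppose that $v\in Z(\g_K)$. The bounds of Lemmas \ref{exit} and \ref{smooth} hold uniformly in $K$ and $v$. We set
\[
\Lambda=\delta K^{1/2},
\]
where $\delta>0$ will be fixed in Step 4 independently of $K$ and $v$. The norm $\norm\cdot_*$ is taken with this $\Lambda$.

\emph{Step 2. The source.}
Write the nonlinearity of $\g_K$ as $F_0(v)+\varepsilon\Sigma$, where $F_0$ is the nonlinearity of $\g$. By symmetry, $\Sigma=\sum_{i=0}^d\Sigma_i$, where
\begin{equation}\label{source}
\iint\Sigma_i\bar\varphi\,dx\,dt=\iint\partial_{s_i}\Gamma\big(X;\rho(t,x_0),\dots,\rho(t,x_d)\big)\,(v\bar\varphi)(t,x_i)\,dX\,dt .
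\end{equation}
We have $|\partial_{s_i}\Gamma|\lesssim K^{d^2}$. For fixed $x_i$, the other variables range over a set of measure $O(K^{-d^2})$. Hence $|\Sigma_i|\lesssim1$. For $|t|\leq1$, we also have $|\Theta_h(t,x-h_i)-p|\lesssim K^{-1}$ on the support of $\Sigma_i$.

We apply the inverse function theorem, using (Z2) and the $C^2$ bound. The solutions of $\Theta_h=p$ with $|t|\leq\frac34$ are uniformly separated, so their number is bounded. Every point with $|t|\leq\frac12$ and $|\Theta_h-p|\lesssim K^{-1}$ lies within $O(K^{-1})$ of one of them. Thus, for $|t|\leq\frac12$, the function $\Sigma$ is supported in boundedly many space-time balls of radius $O(K^{-1})$. In particular,
\begin{equation}\label{size}
\int_{|t|\leq1/2}\norm{\Sigma}_{L^2}\,dt\lesssim1,\qquad\int_{|t|\leq1/2}\norm\Sigma_{L^1}\,dt\lesssim K^{-d-1}.
\end{equation}

By (Z1), one of the balls for $\Sigma_0$ is centered at the origin. All the other balls lie at a distance at least $r_0>0$ from the origin, with $r_0$ independent of $K$. For $\Sigma_0$ this is the separation just noted. For $\Sigma_i$ with $i\geq1$, it holds because $\rho$ is close to $p_i$ on the support, while $\rho(0,0)=p_0\neq p_i$.

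\emph{Step 3. High frequencies of the unperturbed nonlinearity.}
We claim that
\begin{equation}\label{claim}
\sup_{|t|\leq1/4}\norm{P_{>\Lambda/2}F_0(w(t))}_*\lesssim\varepsilon K^{-d-1}\Lambda^{d/2}.
\end{equation}
Let $N=4(\nu+d+1)$. For $0\leq k\leq N+1$, put
\[
L_k=K^{\frac14+\frac k{8N}},\qquad I_k=\Big\{|t|\leq\frac12-\frac k{4N}\Big\},\qquad
\alpha_k=\sup_{I_k}\norm{P_{>L_k}w}_{L^2},\qquad\beta_k=\sup_{I_k}\norm{P_{>L_k}w}_* .
\]
For large $K$, all $L_k$ are less than $\Lambda$.

Split $w=w^\flat+z$ with $w^\flat=P_{\leq L_k}w$. Since $\g$ is fixed, \eqref{moser} gives $\norm{F_0(w^\flat)}_{H^r}\lesssim_rL_k^r$ for every $r$. Hence, for $L\geq L_{k+1}/4$,
\[
\norm{P_{>L}F_0(w^\flat)}_{L^2}\lesssim_r(L_k/L_{k+1})^r,
\]
which is $O(K^{-B})$. Next, \eqref{FH} and Taylor's formula give
\[
\norm{F_0(w)-F_0(w^\flat)}_{L^2}\lesssim\norm z_{L^2},\qquad\norm{F_0(w)-F_0(w^\flat)-DF_0(w^\flat)z}_{L^1}\lesssim\norm z_{L^2}^2 .
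\]
The term $DF_0(w^\flat)z$ is an integral in $h$ of translates of $z$ and $\bar z$, multiplied by smooth coefficients. The derivatives of order $r$ of these coefficients are $O(L_k^r)$, with constants integrable in $h$. So $\norm{DF_0(w^\flat)z}_*\lesssim\norm z_*$ by \eqref{star}. Therefore, on $I_k$ and for $L\geq L_{k+1}/4$,
\begin{equation}\label{high}
\norm{P_{>L}F_0(w)}_{L^2}\lesssim\alpha_k+K^{-B},\qquad\norm{P_{>L}F_0(w)}_*\lesssim\beta_k+\Lambda^{d/2}\alpha_k^2+K^{-B}.
\end{equation}

Apply Lemma \ref{exit} with $L=L_{k+1}/4$, and use \eqref{star}, \eqref{size} and \eqref{high}. For $k<N$ and $B$ large, we obtain
\[
\alpha_{k+1}\lesssim K^{-1/4}\alpha_k+\varepsilon,\qquad
\beta_{k+1}\lesssim K^{-1/4}\big(\beta_k+\Lambda^{d/2}\alpha_k^2\big)+\varepsilon K^{-d-1}\Lambda^{d/2}.
\]
Since $\alpha_0\lesssim1$, the first inequality gives $\beta_k\leq\alpha_k\lesssim\varepsilon$ for $4\nu\leq k\leq N$. As $\varepsilon\leq K^{-d-1}$, another $4(d+1)$ steps of the second inequality give $\beta_N\lesssim\varepsilon K^{-d-1}\Lambda^{d/2}$. Now \eqref{high} with $k=N$ and $L=\Lambda/2$ proves \eqref{claim}.

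\emph{Step 4. A test wave.}
Let $\vartheta\geq0$ be smooth, nonzero and supported in $\{1\leq|\xi|\leq2\}$. Set
\[
\varphi(t,x)=\int e^{i(x\cdot\xi-t|\xi|^2)}\vartheta(\xi/\Lambda)\,d\xi .
\]
This is a free wave, so \eqref{duh} gives
\begin{equation}\label{zero}
\iint\big(F_0(v)+\varepsilon\Sigma\big)\bar\varphi\,dx\,dt=0 .
\end{equation}
By \eqref{support} and the integration by parts used in Lemma \ref{exit}, the times $|t|\geq C_1/\Lambda$ contribute $O(\Lambda^{-B})$. There remain three contributions from $|t|\leq C_1/\Lambda$.

(i) We have $\varphi=P_{>\Lambda/2}\varphi$, and the norm of $\varphi(t)$ dual to $\norm\cdot_*$ is $O(\Lambda^{d/2})$. By \eqref{claim}, the contribution of $F_0(v)$ is
\[
O\big(\Lambda^{-1}\cdot\varepsilon K^{-d-1}\Lambda^{d/2}\cdot\Lambda^{d/2}\big)=O\big(\varepsilon K^{-d-1}\Lambda^{d-1}\big).
\]

(ii) On the balls of Step 2 away from the origin, we have $|x|\geq r_0/2$. There $|\varphi|\lesssim\Lambda^{d/2}$. This follows from non-stationary phase if $|t|\leq r_0/(16\Lambda)$, and from the dispersive estimate otherwise. By \eqref{size}, these balls contribute $O(\varepsilon K^{-d-1}\Lambda^{d/2})$.

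(iii) Let $\varepsilon\mathcal I$ be the contribution of the ball at the origin. In \eqref{source} with $i=0$, put $h_i'=x_i-x_0$, so that $|h'-h|\lesssim K^{-1}$. Near the origin, change variables from $(t,x_0)$ to $S=\Theta_{h'}(t,x_0)$, and integrate by parts in $s_0$. This gives
\[
\mathcal I=-\iint\Gamma(0,h';S)\,\partial_{s_0}\Big[\frac{v\bar\varphi}{|J_{h'}|}\circ\Theta_{h'}^{-1}\Big]\,dS\,dh' .
\]
The weight $\Gamma$ is nonnegative, with integral $K^{-d-2}$. By Cramer's rule, $\partial t/\partial s_0=M_{h'}/J_{h'}$. Since $|\varphi|+|\nabla_x\varphi|\lesssim\Lambda^{d+1}$ and $v$ is bounded in $C^2$, we have
\[
\partial_{s_0}\Big[\frac{v\bar\varphi}{|J_{h'}|}\circ\Theta_{h'}^{-1}\Big]=\frac{vM_{h'}}{J_{h'}|J_{h'}|}\,\partial_t\bar\varphi+O(\Lambda^{d+1}).
\]
On the support, $|t|+|x_0|\lesssim K^{-1}$. Hence
\[
\partial_t\varphi=-i\Lambda^{d+2}\Big(\int|\xi|^2\vartheta\,d\xi+O(\delta^2)+O(\Lambda/K)\Big),
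\]
where the constant in $O(\delta^2)$ does not depend on $\delta$. The coefficient of $\partial_t\bar\varphi$ differs by $O(K^{-1})$ from its value at $(t,x_0,h')=(0,0,h)$. That value is bounded away from zero, by (Z1) and the $C^2$ bound. We now fix $\delta$ small. For large $K$, we obtain
\[
|\mathcal I|\gtrsim K^{-d-2}\Lambda^{d+2}=\delta^2K^{-d-1}\Lambda^d .
\]

Insert (i)--(iii) into \eqref{zero} and divide by $\varepsilon K^{-d-1}\Lambda^d$. With $B$ large in terms of $\nu$, the result is
\[
\delta^2\lesssim\Lambda^{-1}+\Lambda^{-d/2}.
\]
This is false for large $K$. Hence $Z(\g_K)=\emptyset$.
\end{proof}

\subsection{Generic flat nonlinearities}
\begin{lemma}\label{flatgeneric}
There is a dense subset of $\X_a$ on which the following holds. For every $v\in\K(\g)$,
\begin{equation}\label{rank}
\det\big(\nabla_{t,x}\rho(t,x_i)\big)_{0\leq i\leq d}=0\qquad\text{whenever }\rho(t,x_i)>a\text{ for all }i.
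\end{equation}
\end{lemma}
\begin{proof}
By Proposition \ref{key} and Baire's theorem, there is a dense set of $\g\in\X_a$ for which $Z_{n,R,h,p}(\g)=\emptyset$ for all admissible integers $n,R$ and rational $h,p$. Take such a $\g$, and suppose that \eqref{rank} fails for some $v\in\K_n(\g)$. After a translation, it fails at $t=0$.

Expand the determinant along the column of time derivatives. One of the cofactors is nonzero. After relabeling the points and moving them slightly, we find a rational $h$ and a point $(0,x_0)$ at which $J_h\neq0$, $M_h\neq0$, and all entries of $\Theta_h$ exceed $a$. These properties persist on a neighborhood $\mathcal U\subset\{|t|<1\}$ of that point, and $\Theta_h(\mathcal U)$ is open.

The set $\{|t|\leq2,\ \rho(t,x)\geq a\}$ is compact. By Sard's theorem, the critical values of $\Theta_h$ on it form a compact null set. So $\Theta_h(\mathcal U)$ contains a rational point $p$, with distinct entries, which is not such a critical value. Translate a preimage of $p$ in $\mathcal U$ to the origin. By compactness, the translated solution lies in $Z_{n,R,h,p}(\g)$ for large $R$. This is a contradiction.
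\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{propB}}\label{final}
For a general $\g$, we use a weak form of \eqref{rank}. Given $v\in H^1$ and real functions $\varphi_0,\dots,\varphi_d\in C_c^\infty(\R^d)$, set
\[
\mathcal D(v;\varphi_0,\dots,\varphi_d)=\det\Big(2\int j\cdot\nabla\varphi_i,\ -\int\rho\nabla\varphi_i\Big)_{0\leq i\leq d}.
\]
For a $C^1$ solution, this is the determinant in \eqref{rank} integrated against $\prod_i\varphi_i(x_i)$. It is continuous with respect to $v$ under weak convergence in $H^1$.

Fix a countable family of test functions with the following property. For every open set $\Omega$, each element of $C_c^\infty(\Omega)$ is a $C^1$ limit of members supported in a fixed compact subset of $\Omega$. For $n\in\mathbb N$ and $\varphi_0,\dots,\varphi_d$ in this family, let $\mathcal B$ be the set of $\g\in\X$ for which some $v\in\K_n(\g)$ satisfies
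\[
|v(0)|^2\geq\frac1n\ \text{ on }\bigcup_i\operatorname{supp}\varphi_i,\qquad|\mathcal D(v(0);\varphi_0,\dots,\varphi_d)|\geq\frac1n .
\]
The set $\mathcal B$ is closed by Lemma \ref{compact}(a). Every nonempty open subset of $\X$ meets $\X_a$ for some $a<1/n$. By Lemma \ref{flatgeneric}, it therefore contains a point outside $\mathcal B$. So $\mathcal B$ is nowhere dense.

Let $\mathcal R$ be the complement of the union of these countably many sets. It is a dense $G_\delta$ subset of $\X$. If $\g\in\mathcal R$ and $v\in\K(\g)$, then time translation and density give
\begin{equation}\label{weakrank}
\mathcal D(v(t);\varphi_0,\dots,\varphi_d)=0\qquad\text{for all }t\text{ and all }\varphi_0,\dots,\varphi_d\in C_c^\infty(\{\rho(t)>0\}).
\end{equation}
Proposition \ref{propB} now follows from Lemma \ref{rigid}. \qed

\appendix
\section{Solutions which keep their shape}\label{appA}
\begin{lemma}\label{rigid}
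Let $\g\in\X$, and let $v\in\K(\g)$ be nonzero and satisfy \eqref{weakrank}. Then $v$ is a solitary wave with $\omega\geq0$. If $d=1$, its velocity is zero.
\end{lemma}

We use three known facts about $\mathcal H=-\Delta-V$, where $V$ is real and bounded.
\begin{itemize}
\item[(a)] If $\sup_t\norm{e^{-it\mathcal H}v_0}_{L^2(|x|>R)}\to0$ as $R\to\infty$, then $v_0$ lies in the closed span of the eigenfunctions of $\mathcal H$. This is the RAGE theorem \cite[Chapter 5]{Tes}.
\item[(b)] If $V\in L^{(d+1)/2}$, then $\mathcal H$ has no positive eigenvalue. For $d=1$ this follows from the asymptotics of the Jost solutions. For $d=3$ it is proved in \cite{KT}.
\item[(c)] An eigenfunction of $\mathcal H$ cannot vanish on a nonempty open set, by unique continuation.
\end{itemize}

\begin{proof}
\emph{Step 1. The density travels at constant speed.}
Fix $t$ and let $\Omega=\{\rho(t)>0\}$. By \eqref{weakrank}, the linear map
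\[
C_c^\infty(\Omega)\ni\varphi\longmapsto\Big(2\int j\cdot\nabla\varphi,\ -\int\rho\nabla\varphi\Big)\in\R\times\R^d
\]
has rank at most $d$. Its second component is onto. Otherwise $e\cdot\nabla\rho=0$ in $\Omega$ for some $e\neq0$. By continuity, $\rho$ would then be a positive constant on a whole line, although it tends to zero at infinity. The range of the map is therefore a graph over $\R^d$. In other words, for some $c\in\R^d$,
\[
\operatorname{div}(2j-c\rho)=0\qquad\text{in }\Omega .
\]

This identity extends to $\R^d$. To see this, test it with $\varphi\,\theta(\rho/\tau)$, where $\varphi\in C_c^\infty(\R^d)$, and $\theta$ is smooth, vanishes near zero and equals one on $[1,\infty)$. The term where the derivative falls on $\theta$ is bounded by
\[
C\int_{0<\rho\leq\tau}\big(|\nabla v|+|v|\big)|\nabla v|,
\]
which tends to zero with $\tau$.

An integrable divergence-free field has integral zero. Hence $c=2\int j/\int\rho$, and $c$ does not depend on $t$ by the conservation laws. Thus $\partial_t\rho+c\cdot\nabla\rho=0$, that is, $\rho(t,x)=\rho(0,x-ct)$. If $d=1$, then \eqref{cone} forces $c=0$. If $d=3$, we reduce to $c=0$ by a Galilean transformation.

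\emph{Step 2. There is only one frequency.}
Now $V=V[\rho]$ is independent of time, and $v(t)=e^{-it\mathcal H}v_0$ with $|v(t)|=|v_0|$. By \eqref{Vbound}, $V$ is bounded and belongs to $L^{(d+1)/2}$. By (a) and (b), the spectral measure of $v_0$ is pure point and supported in $[-\norm V_{L^\infty},0]$. So $v$ extends to an entire function of $t$ of exponential type, with values in $H^2\subset C^0$.

If $v_0(x)\neq0$, the identity $v(t,x)\overline{v(\bar t,x)}=|v_0(x)|^2$ extends to all complex $t$. Hence $v(\cdot,x)$ has no zeros. Hadamard's factorization theorem gives
\[
v(t,x)=e^{i\omega(x)t}v_0(x),
\]
where $\omega=-\mathcal Hv_0/v_0$ is real and continuous on $\Omega$.

Choose $\omega_0\geq0$ such that the projection $\phi$ of $v_0$ onto $\ker(\mathcal H+\omega_0)$ is nonzero. By the mean ergodic theorem,
\[
\phi=\lim_{T\to\infty}\frac1T\int_0^Te^{-i\omega_0t}v(t)\,dt=\mathbf 1_{\{\omega=\omega_0\}}v_0 .
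\]
This eigenfunction vanishes on the open set $\{x\in\Omega:\omega(x)\neq\omega_0\}$, which is therefore empty by (c). So $v(t)=e^{i\omega_0t}\phi$, and $\phi$ is a profile.
\end{proof}

\section{Proof of Corollary \ref{all}}\label{appB}
Since $f_0$ is bounded from above and $g$ is bounded, we have $G(s)\leq Cs$. Moreover $|U(h,s,\sigma)|\lesssim\langle h\rangle^{-2}s$. Conservation of mass and energy then gives
\[
\norm{\partial_xu(t)}_{L^2}^2\leq E(u(0))+C\norm{u(0)}_{L^2}^2 .
\]
Every $H^1$ solution is therefore global and bounded, and Theorem \ref{main} applies. \qed

\end{document}
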